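\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CN}{\mathcal N}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}{\mathbf r}
\newcommand{\bx}{\mathbf x}
\newcommand{\bH}{\mathbf H}
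\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Convergence and recurrence for multiplicative actions]{Convergence and recurrence for finitely generated multiplicative actions, and Pythagorean triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mean convergence and multiple recurrence conjectures of Frantzikinakis for finitely generated multiplicative actions. Our results allow several actions and, besides any number of linear factors, one irreducible quadratic factor in the iterates. In particular, every finitely generated action is recurrent along Pythagorean triples. We also disprove the remaining half of the convergence conjecture, which concerns arbitrary actions. The main tool is a theorem stating that the joint law of the numbers of prime factors of these forms is asymptotically translation invariant in total variation.
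\end{abstract}

\maketitle

\section{Introduction}

A \emph{multiplicative action} on a Lebesgue probability space $(X,\mathcal X,\mu)$ is a family $(T_n)_{n\in\N}$ of invertible measure preserving maps with $T_{mn}=T_mT_n$. It extends to the positive rationals, and it is \emph{finitely generated} if $T_p$ takes finitely many values as $p$ runs over the primes. The model example is $T_n=T^{\Omega(n)}$, where $\Omega$ counts prime factors with multiplicity.

Recurrence for such actions governs the partition regularity of homogeneous equations. For instance, the Erd\H os--Graham problem on monochromatic Pythagorean triples would be solved if, for every action and every set $A$ of positive measure, there were $m>n$ with
\begin{equation}\label{E:pyth}
\mu(T^{-1}_{2mn}A\cap T^{-1}_{m^2-n^2}A\cap T^{-1}_{m^2+n^2}A)>0.
\end{equation}
With such questions in mind, Frantzikinakis \cite{Fr25} studied the averages
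\begin{equation}\label{E:avg}
\E_{m,n\in[N]}\,T_{R_1(m,n)}F_1\cdots T_{R_\ell(m,n)}F_\ell,
\end{equation}
where each $R_j$ is a constant times a product of integer powers of linear forms. For finitely generated actions he proved convergence and recurrence in two cases: when the $R_j$ are pairwise independent linear forms, and when $\ell=2$ and $R_2$ involves only two forms, subject to an independence condition. He then stated two conjectures, each with two halves.

His Conjecture 1 asserts that the averages \eqref{E:avg} converge in $L^2(\mu)$ for every finitely generated action. It also asserts this for every action, provided the $R_j$ have degree $0$ and are multiplicatively independent modulo constants.

His Conjecture 2 asserts that $\mu(A\cap T^{-1}_{R_1(m,n)}A\cap\dots\cap T^{-1}_{R_\ell(m,n)}A)$ has a positive lower average for every finitely generated action, provided that at some point of $\Z_+^2$ we have $R_2=\dots=R_\ell=1$, while $R_1$ equals $1$ or has a simple zero. It also asserts this for every action, provided the $R_j$ have degree $0$ and all equal $1$ at that point.

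We prove the first halves of both conjectures (Theorems \ref{T:conv} and \ref{T:rec}), for several actions and with an irreducible quadratic factor allowed. This gives \eqref{E:pyth}, with lower bound $\mu(A)^3-\varepsilon$, for all finitely generated actions. We also show that the second half of Conjecture 1 is false (Theorem \ref{T:counter}), so that conjecture is completely settled. We do not settle the second half of Conjecture 2; we prove it only when two linear forms occur (Proposition \ref{P:two}).

\subsection*{Related work}
Charamaras, Koutsogiannis, and Tsinas \cite{CKT26} proved convergence for commuting finitely generated actions when $R_1=\dots=R_\ell=n$. They conjectured the same for actions generating a nilpotent group, and Theorem \ref{T:conv} includes this.

Property \eqref{E:pyth} was known for rotations by finite-valued multiplicative functions \cite{FKM25}, for pretentious actions \cite{FM25}, and for Kronecker actions \cite{AM26}. None of these classes contains $T^{\Omega(n)}$ when $T$ is weakly mixing and non-trivial. Leng, McNamara, and Mountakis \cite{LMM26} handle arbitrary actions when one iterate carries an additional free parameter, which leads to the equation $x^2+y^2w^2=z^2$.

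Translation invariance of the law of $\Omega(n)$ is due to Bergelson and Richter \cite{BR22}. Versions for a single binary form and for $(\Omega(n),\Omega(n+1))$ appear in \cite{QZ26} and \cite{WY26}. Correlations of multiplicative functions along linear forms and one quadratic form were treated by Frantzikinakis and Host \cite{FH17}, and we use their idea of removing the quadratic form by an orthogonality criterion in a quadratic field.

\subsection*{Notation and conventions}
We write $[N]=\{1,\dots,N\}$, $\Z_+=\N\cup\{0\}$, $e(t)=e^{2\pi it}$, $TF=F\circ T$, and $\E$ for averages. We set $T_r=T_{|r|}$ for $r<0$. Iterates may be defined arbitrarily at the $O(N)$ points where one of the forms vanishes. The term $o(1)$ refers to $N\to\infty$ with all other parameters fixed, and it is uniform in all bounded test functions.

A \emph{window} is a pair $(D,\Lambda)$, where $D\subset\R^2$ is a bounded convex set with non-empty interior and $\Lambda$ is a coset of a finite index subgroup of $\Z^2$. We average over $v=(m,n)\in ND\cap\Lambda$. The window $((0,1]^2,\Z^2)$ gives $[N]^2$.

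\section{Main results and applications}

\subsection{Multiple recurrence and convergence}
Throughout, $Q\in\Z[m,n]$ is a quadratic form irreducible over $\Q$, and $L_1,\dots,L_s\in\Z[m,n]$, $s\ge1$, are pairwise independent non-zero linear forms.

\begin{definition}
The family $R_1,\dots,R_\ell$ is \emph{admissible} if
\begin{equation}\label{E:R}
R_j=c_j\,Q^{b_{0j}}\prod_{i=1}^sL_i^{b_{ij}},\qquad c_j\in\Q\setminus\{0\},\quad b_{ij}\in\Z.
\end{equation}
It has \emph{independent linear parts} if the matrix $(b_{ij})_{i\in[s],j\in[\ell]}$ has rank $\ell$.

It is \emph{normalized, with orders} $o_1,\dots,o_\ell\in\Z$, if there are $v_0\in\Z^2$ and $w\in\Q^2$ with the following two properties:
\begin{enumerate}
\item $t^{-o_j}|R_j(v_0+tw)|\to1$ as $t\to0^+$, for each $j$;
\item for small $t>0$, the point $v_0+tw$ lies in a connected component $\CU$ of the set $\{QL_1\cdots L_s\ne0\}\subset\R^2$ that meets $(0,\infty)^2$.
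\end{enumerate}
\end{definition}

If only linear factors occur, we take $Q=m^2+n^2$ and $b_{0j}=0$. The recurrence hypotheses of Conjecture 2 and of Theorems 2.1 and 2.2 in \cite{Fr25} make the family normalized, with $o_1\in\{0,1\}$ and $o_j=0$ for $j\ge2$. Indeed, the forms there have non-negative coefficients, so one can take for $v_0$ the given point and for $w$ a suitable positive multiple of $(1,1)$.

\begin{theorem}[Convergence]\label{T:conv}
Let $T_{1,n},\dots,T_{\ell,n}$ be finitely generated actions on $(X,\mathcal X,\mu)$, and let $R_1,\dots,R_\ell$ be admissible. Suppose that the actions generate a nilpotent group, or that the family has independent linear parts. Then for every window and all $F_1,\dots,F_\ell\in L^\infty(\mu)$, the averages
\begin{equation}\label{E:main}
\E_{v\in ND\cap\Lambda}\,T_{1,R_1(v)}F_1\cdots T_{\ell,R_\ell(v)}F_\ell
\end{equation}
converge in $L^2(\mu)$.
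\end{theorem}

\begin{theorem}[Recurrence]\label{T:rec}
Let $T_{1,n},\dots,T_{\ell,n}$ be finitely generated actions, let $R_1,\dots,R_\ell$ be admissible and normalized, and let $\mu(A)>0$. Put
\[
I(v)=\mu(A\cap T_{1,R_1(v)}^{-1}A\cap\dots\cap T_{\ell,R_\ell(v)}^{-1}A).
\]
\begin{enumerate}
\item If the actions commute, then $\lim_{N\to\infty}\E_{v\in[N]^2}I(v)>0$.
\item If the family has independent linear parts and at most one order $o_j$ is non-zero, then for every $\varepsilon>0$ the set $\{v\in\N^2\colon I(v)\ge\mu(A)^{\ell+1}-\varepsilon\}$ has positive lower density. The actions need not commute.
\end{enumerate}
\end{theorem}

Taking all the actions equal gives the first halves of Conjectures 1 and 2. The families in Theorems 2.1 and 2.2 of \cite{Fr25} have independent linear parts, so the convergence and recurrence statements there are special cases. The exception is Theorem 2.2(iii) of \cite{Fr25}, in which one action may be infinitely generated.

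\begin{theorem}[A counterexample]\label{T:counter}
Let $R=m(m+2n)/(m+n)^2$ and
\[
R_1=R,\qquad R_2=R^2\,(m/n)^5,\qquad R_3=R^3\,((m+n)/n)^5.
\]
These functions have degree $0$ and are multiplicatively independent modulo constants. There are a multiplicative action and $F_1,F_2,F_3\in L^\infty(\mu)$ for which the averages \eqref{E:avg} do not converge, even weakly.
\end{theorem}

\subsection{The joint law of the numbers of prime factors}
Fix a partition of the primes into non-empty sets $\CP_1,\dots,\CP_k$. Let $a\colon\Q^*\to\Z^k$ be the homomorphism with $a(-1)=0$ that sends each $p\in\CP_i$ to the $i$-th basis vector, and put $a(0)=0$. Let $K$ be the splitting field of $Q$, and let
\[
Y(v)=\big(a(Q(v)),a(L_1(v)),\dots,a(L_s(v))\big)\in(\Z^k)^{s+1}.
\]
In Section \ref{S:one} we define subgroups $H_K$ and $H=H_\Q$ of $\Z^k$. Put $\bH=H_K\times H^s$.

\begin{theorem}[Asymptotic invariance]\label{T:inv}
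For every window the following hold.
\begin{enumerate}
\item For every $h\in\bH$, as $N\to\infty$,
\[
\sup_{\Phi\colon(\Z^k)^{s+1}\to[-1,1]}\big|\E_{v\in ND\cap\Lambda}\big(\Phi(Y(v)+h)-\Phi(Y(v))\big)\big|\to0.
\]
\item The law of $Y(v)+\bH$, for $v$ uniform in $ND\cap\Lambda$, converges in total variation to a probability measure on $(\Z^k)^{s+1}/\bH$.
\end{enumerate}
\end{theorem}

When $k=1$ we have $a=\Omega$ and $\bH=\Z^{s+1}$.

\subsection{Pythagorean triples and other applications}
\begin{corollary}\label{C:pyth}
For a finitely generated action, $\mu(A)>0$, and $\varepsilon>0$, the measure in \eqref{E:pyth} is at least $\mu(A)^3-\varepsilon$ for a set of pairs $m>n$ of positive lower density. Consequently, for every finite coloring of $\Z_+^k$ there are $x,y,z\in\N$ with $x^2+y^2=z^2$ such that $a(x),a(y),a(z)$ have the same color.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:rec}(2) to $R_1=2mn/(m^2+n^2)$ and $R_2=(m^2-n^2)/(m^2+n^2)$, with $v_0=(1,0)$ and $w=(0,1/2)$. By symmetry we may assume $m>n$.

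For the second claim, take a color class $E$ of positive upper density. Furstenberg's correspondence principle gives a $\Z^k$-action $S$ and a set $A$, and we apply the first claim to $T_n=S^{a(n)}$. We obtain $m>n$ and $u\in\Z_+^k$ such that $u+a(2mn)$, $u+a(m^2-n^2)$, and $u+a(m^2+n^2)$ lie in $E$. Multiply the triple by an integer $t$ with $a(t)=u$.
\end{proof}

The family $m,n,m+n,mn$ is normalized, with $v_0=(1,0)$ and $w=(0,1)$. So Theorems \ref{T:conv} and \ref{T:rec} solve Problem 6 of \cite{Fr25}.

As in \cite{Fr25}, call $F$ \emph{aperiodic} if its spectral measure is carried by the multiplicative functions that have mean zero on every infinite arithmetic progression.

\begin{corollary}\label{C:van}
Let the actions be finitely generated and the family admissible. Suppose that for some $i\in[s]$ we have $b_{i1}=\pm1$ and $b_{ij}=0$ for all $j\ge2$. If $F_1$ is aperiodic for $T_{1,n}$, then the averages \eqref{E:main} tend to $0$ in $L^2(\mu)$.
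\end{corollary}

This solves Problem 5 of \cite{Fr25}. Combined with Theorem 6.3 there, it also solves Problem 4 for finitely generated actions.

\section{Proof strategy and main ideas}

A finitely generated action has the form $T_n=S^{a(n)}$ for a $\Z^k$-action $S$. Theorem \ref{T:inv} therefore turns \eqref{E:main} into a combination of F\o lner averages of $\Z^r$-actions, to which the additive theory applies.

When $\Phi$ is a product of functions of the separate coordinates, Theorem \ref{T:inv}(1) follows from Gowers uniformity, much as in \cite{FH17,Fr25}. The difficulty is to pass to a general $\Phi$. The number of likely values of $Y$ tends to infinity, so qualitative estimates cannot be summed over them.

We split the primes at $N^{1/u}$. The large primes contribute only $u^{O(1)}$ possible values. After fixing these values, we remove the large primes by the orthogonality criterion and the Cauchy--Schwarz inequality. What remains involves only small primes, and a sieve replaces it by a model with independent coordinates, at a cost $e^{-cu}$ that beats $u^{O(1)}$.

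In this model any two copies of $\Phi$ share at most one variable. As in the counting lemma for linear hypergraphs \cite{KNRS10}, such an expression is controlled by the cut norm. Weak regularity then reduces $\Phi$ to a bounded number of product functions.

For the counterexample, three primes larger than $N^{3/4}$ rarely divide $m,m+n,m+2n$ for some $m,n\le N$, in the sense that the triples which do so form a very sparse set. A cubic form supported on these triples affects the averages at scale $N$ and is almost invisible at much larger scales.

\section{Background and preliminary results}

\subsection{Orthogonality in number fields}
In this subsection and in Section \ref{S:one}, $K$ is $\Q$ or a quadratic field, $d$ is its degree, and $\CO$ is its ring of integers. We normalize volume on $K_\R=K\otimes\R$ so that $\CO$ has covolume $1$. Let $\CN$ be the absolute norm, and write $a_K=a\circ\CN$, for elements and for ideals. The totally positive elements are those in the identity component $K_\R^+$ of $K_\R^*$. Let $\mathrm{Cl}_q$ be the narrow ray class group modulo $q\in\N$. We use two forms of the prime ideal theorem \cite{He20,Mi56}.
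\begin{itemize}
\item[(H1)] The sum of $1/\CN\fp$ over the prime ideals in any class of $\mathrm{Cl}_q$ diverges.
\item[(H2)] If $U\subset K_\R^*$ is open and non-empty, then for large $x$ the set $xU$ contains $\gg_{q,U}x^d/\log x$ prime elements $\pi\equiv1\pmod q$.
\end{itemize}

For a finite set $B$ of non-zero ideals, or of generators of distinct ideals, put
\[
\sigma(B)=\sum_{\beta\in B}\frac1{\CN\beta},\qquad
V(B)=\frac1{\sigma(B)^2}\sum_{\beta,\beta'\in B}\frac1{\CN\operatorname{lcm}(\beta,\beta')}-1.
\]
If $B$ consists of primes, then $V(B)\le1/\sigma(B)$. If $B=B_1\cdots B_r$ for pairwise disjoint sets of primes $B_i$, then $1+V(B)=\prod_i(1+V(B_i))$.

Let $D\subset K_\R$ be bounded and convex. On $ND\cap\CO$, the function $\sigma(B)^{-1}\sum_\beta\one_{\beta\mid\alpha}$ has asymptotic mean $1$ and variance $V(B)$. The Cauchy--Schwarz inequality gives the following form of the Tur\'an--Kubilius inequality (compare \cite{BR22}): for $\xi\colon\CO\to[-1,1]$ supported in $ND$,
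\begin{equation}\label{E:TK}
\Big|\sum_\alpha\xi(\alpha)-\frac1{\sigma(B)}\sum_{\beta\in B}\sum_\alpha\xi(\beta\alpha)\Big|\le\big(\vol(D)V(B)^{1/2}+o(1)\big)N^d.
\end{equation}

By the unit theorem, every principal ideal has a generator $\pi$ whose conjugates all have absolute value $\gg_K(\CN\pi)^{1/d}$. We call such generators \emph{balanced}. The next lemma is a version of the Daboussi--K\'atai criterion \cite{Ka86}, in the dyadic form of \cite{BSZ13}.

\begin{lemma}\label{L:katai}
Let $B$ be a finite set of non-associate balanced primes, and let $f,\xi\colon\CO\to[-1,1]$, with $\xi$ supported in $ND$. Suppose that $f(\pi\alpha)$ does not depend on $\pi\in B$, and that
\[
\Big|\sum_\alpha\xi(\pi\alpha)\xi(\pi'\alpha)\Big|\le\eta N^d/\CN\pi\quad\text{for all distinct }\pi,\pi'\in B.
\]
Then $N^{-d}|\sum_\alpha f(\alpha)\xi(\alpha)|\ll_{K,D}\sigma(B)^{-1/2}+\eta^{1/2}+o(1)$.
\end{lemma}

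\begin{proof}
Write $\tilde f(\alpha)=f(\pi\alpha)$. By \eqref{E:TK}, it suffices to bound $\sigma(B)^{-1}\sum_\alpha\tilde f(\alpha)\sum_\pi\xi(\pi\alpha)$. Let $B_i=\{\pi\in B\colon2^i\le\CN\pi<2^{i+1}\}$. Since the primes are balanced, only $O(2^{-i}N^d)$ elements $\alpha$ satisfy $\pi\alpha\in ND$ for some $\pi\in B_i$. By Cauchy--Schwarz in $\alpha$, the block $B_i$ contributes
\[
\ll2^{-i}N^d\big(|B_i|^{1/2}+\eta^{1/2}|B_i|\big)
\]
to the double sum. Finally, $\sum_i2^{-i}|B_i|\ll\sigma(B)$ and $\sum_i2^{-i}|B_i|^{1/2}\ll\sigma(B)^{1/2}$.
\end{proof}

\subsection{Gowers norms and nilsequences}
We use four results, with the terminology of \cite{GT10b}. A \emph{horizontal character} of $G/\Gamma$ is a continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subset\Z$. Its \emph{size} is the largest of its absolute values on the Mal'cev generators. We write $\|\cdot\|$ for the distance to $\Z$.

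\smallskip
(G1) \emph{Generalized von Neumann theorem} \cite[Lemma 4.4, Proposition 7.1]{GT10a}. Fix pairwise independent integer linear forms $M_1,\dots,M_t$ on $\Z^2$, a residue class, $C\in\N$, and $\varepsilon>0$. There is $\delta>0$ such that the following holds for large $N$. Let $f_1,\dots,f_t$ be bounded by $2$ and supported on $[CN]$, and suppose one of them has $U^{t+1}[CN]$ norm at most $\delta$. Then the sum of $\prod_if_i(M_i(v))$, over the points of the class in any convex subset of a fixed dilate of $[-N,N]^2$, is at most $\varepsilon N^2$ in absolute value. (The congruence is encoded by two additional forms.)

\smallskip
(G2) \emph{Arithmetic regularity} \cite[Theorem 1.2]{GT10b}, which rests on \cite{GTZ12}. Given $t\in\N$, $\varepsilon>0$, and a growth function $\mathcal F$, every $f\colon[N]\to[0,1]$ is a sum $f_{\rm nil}+f_{\rm sml}+f_{\rm unf}$ of $1$-bounded functions such that, for some $M=O_{t,\varepsilon,\mathcal F}(1)$,
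\[
\|f_{\rm sml}\|_2\le\varepsilon,\qquad\|f_{\rm unf}\|_{U^{t+1}[N]}\le1/\mathcal F(M),\qquad f_{\rm nil}(n)=F(g(n)\Gamma,\,n\bmod q,\,n/N).
\]
Here $G/\Gamma$ is a filtered nilmanifold of degree at most $t$. Its complexity, the integer $q$, and the Lipschitz norm of $F$ are at most $M$. The sequence $g(n)=g_0g_1^{\binom n1}\cdots g_t^{\binom nt}$, $g_i\in G_{(i)}$, is $(\mathcal F(M),N)$-irrational. We need only the following consequence of irrationality \cite[Appendix A]{GT10b}. If $\mathcal F(M)$ is large in terms of $M$ and $A$, then $\|\chi(g_i)\|\ge A/N^i$ for every horizontal character $\chi$ of size at most $A$ that vanishes on $G_{(i+1)}$ but not on $G_{(i)}$.

\smallskip
(G3) \emph{Equidistribution} \cite[Theorem 2.9]{GT12}. Suppose that a Lipschitz function of mean zero has average at least $\eta$ in absolute value along a polynomial orbit $(g(n)\Gamma)_{n\in[N]}$. Then there is a non-zero horizontal character $\chi$ of size $O(1)$ such that $\chi(g(n))=\sum_i\theta_i\binom ni$, with $\|\theta_i\|\ll N^{-i}$ for $i\ge1$. The constants depend on $\eta$, the Lipschitz norm, and the complexity.

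\smallskip
(G4) A bounded function whose $U^{t+1}[N]$ norm is small enough has small correlation with all sequences of the form $F(g(n)\Gamma,n\bmod q,n/N)$ of degree at most $t$ and given complexity \cite[Appendix G]{GTZ11}. It also has small averages on all progressions of given density.

\subsection{A sieve estimate}
The next lemma is a version of the Kubilius model.

\begin{lemma}\label{L:sieve}
Let $g_1,\dots,g_r\in\Z[x_1,\dots,x_n]$, let $z$ be large in terms of $r$, and let $u\ge1$. Put $y=N^{1/u}$ and $\kappa=1/(20n)$. Assume the following.
\begin{enumerate}
\item For each prime $p>z$ and a uniformly random point modulo $p^2$, the event $p\mid g_i$ has probability $\rho_i(p)/p+O(p^{-2})$, where $\rho_i(p)\in\{0,1,2\}$. The event $p^2\mid g_i$, and for $i\ne i'$ the event that $p$ divides both $g_i$ and $g_{i'}$, have probability $O(p^{-2})$. These constants are absolute.
\item $\bx\in\Z^n$ is a random vector, depending on $N$. For every modulus $m$ with no prime factor $\le z$, it lies in each class modulo $m$ with probability $m^{-n}+O(N^{-1/2})$.
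\end{enumerate}
Then the law of the array $(\ord_pg_i(\bx))_{i\in[r],\,z<p\le y}$ is within total variation distance
\[
O_r(e^{-\kappa u}+1/z)+o(1)
\]
of the law of independent Bernoulli variables with means $\rho_i(p)/p$.
\end{lemma}

\begin{proof}
Give $p\in(z,y]$ the state $0$ if $p\nmid g_1\cdots g_r$, the state $i$ if $p$ divides this product exactly once and divides $g_i$, and the state $*$ otherwise. The state depends only on $\bx\bmod p^2$. Consider the model in which the states are independent and come from uniform residues. By (1), it is within $O_r(1/z)$ of the Bernoulli array, and a $*$ occurs in it with probability $O_r(1/z)$.

For a configuration of states, let $m$ be the product of the primes with non-zero state. In the model,
\[
\E\,m^{1/\log y}\le\prod_{p\le y}\Big(1+O_r\Big(\frac{\log p}{p\log y}\Big)\Big)\ll_r1.
\]
So $m>N^\kappa$ has model probability $O_r(e^{-\kappa u})$.

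There are $O(N^{2\kappa})$ configurations with no $*$ and $m\le N^\kappa$. Fix one. Impose its states at the primes dividing $m$, and sift $g_1\cdots g_r$ by the remaining primes in $(z,y]$. We use the fundamental lemma \cite[Lemma 6.3]{IK04} with dimension $O(r)$ and level $N^\kappa=y^{\kappa u}$. It has relative error $O_r(e^{-\kappa u})$, and here it involves at most $N^\kappa$ remainders, each to a modulus at most $N^{3\kappa}$. By (2), the true probability of the configuration is therefore at least $1-O_r(e^{-\kappa u})$ times its model probability, minus $O(N^{\kappa+3\kappa n-1/2})$. Summing these lower bounds gives the claim, since $3\kappa+3\kappa n<1/2$.
\end{proof}

\subsection{Results from ergodic theory}
We use three facts.

\smallskip
(E1) If $U_1,\dots,U_\ell$ are $\Z^r$-actions that generate a nilpotent group, then the averages of $\prod_jU_j^xF_j$ converge in $L^2(\mu)$ along every F\o lner sequence \cite{Wa12,ZK16}. Interlacing two sequences shows that the limit does not depend on the sequence, and that convergence is uniform over translates.

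\smallskip
(E2) Let $U_1,\dots,U_\ell$ be commuting actions of an abelian group, let $\mu(A)>0$, and put $J(x)=\mu(A\cap U_1^{-x}A\cap\dots\cap U_\ell^{-x}A)$. By the IP Szemer\'edi theorem \cite{FK85}, there is no sequence $(x_i)$ such that $J(\sum_{i\in\alpha}x_i)<1/\max\alpha$ for all non-empty finite sets $\alpha\subset\N$. For the group $\Z^r$, it follows that the limit of the F\o lner averages of $J$ is positive, since otherwise such a sequence could be chosen inductively.

\smallskip
(E3) For any sub-$\sigma$-algebras $\CI_j$, we have $\int\one_A\prod_{j=1}^\ell\E(\one_A|\CI_j)\,d\mu\ge\mu(A)^{\ell+1}$ \cite[Lemma 1.6]{Chu11}.

\section{Invariance and uniformity for a single form}\label{S:one}

\subsection{The group $H_K$}
Call a pair $(x,c)\in\Z^k\times\mathrm{Cl}_q$ \emph{frequent} if $\sum1/\CN\fp=\infty$, the sum being over the prime ideals $\fp\nmid q$ with $(a_K(\fp),[\fp])=(x,c)$. Primes of degree $2$ have a convergent sum, so $x$ is then a basis vector whose set $\CP_i$ has divergent sum of reciprocals.

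Let $\Theta_q$ be the group generated by the frequent pairs. Its projection $Z_K$ to $\Z^k$ does not depend on $q$, and $Z_K\subset Z_\Q$. Put $H(q)=\{h\colon(h,1)\in\Theta_q\}$.

By (H1), every class $c$ occurs in a frequent pair. Hence every element of $Z_K$ is congruent modulo $H(q)$ to a basis vector, and $[Z_K:H(q)]\le k$. Also, $H(q')\subset H(q)$ when $q\mid q'$. Choose $q_0$ so that the index is maximal, and define $H_K=H(q_0)$. Then
\[
H_K=H(qq_0)\subset H(q)\quad\text{for every }q.
\]
Any multiple of $q_0$ would serve equally well, so we use the same $q_0$ for $\Q$ and for the splitting field of $Q$.

For $K=\Q$ the next result is close to results in \cite{BR22,CKT26}. The device of comparing sets of integers with matching sizes comes from \cite{BR22}.

\begin{proposition}\label{P:one}
Let $D\subset K_\R$ be bounded and convex, $q\in\N$, $\alpha_0\in\CO$, and $h\in H_K$. Uniformly in $\phi\colon\Z^k\to[-1,1]$,
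\[
\sum_{\alpha\in ND,\ \alpha\equiv\alpha_0\,(q)}\big(\phi(a_K(\alpha)+h)-\phi(a_K(\alpha))\big)=o(N^d).
\]
\end{proposition}

\begin{proof}
Take any $N_l\to\infty$ and any functions $\phi_l$. For $x\in\Z^k$ and $g\in K_\R^*$, define
\[
\psi(x,g)=\lim_l\frac1{N_l^d\,\CN g}\sum_{\alpha\in N_lgD,\ \alpha\equiv\alpha_0\,(q)}\phi_l(x+a_K(\alpha)),
\]
where the limit is along an arbitrary non-principal ultrafilter. It suffices to prove that $\psi(h,1)=\psi(0,1)$.

The function $\psi$ is bounded. Counting lattice points gives
\begin{equation}\label{E:cont}
|\psi(x,g)-\psi(x,gg')|\le\|\one_D-(\CN g')^{-1}\one_{g'D}\|_{L^1},
\end{equation}
and the right side tends to $0$ as $g'\to1$. If $B$ is a finite set of non-associate elements $\beta\equiv1\pmod q$, then \eqref{E:TK} gives, uniformly in $x$ and $g$,
\begin{equation}\label{E:harm}
\psi(x,g)=\frac1{\sigma(B)}\sum_{\beta\in B}\frac{\psi(x+a_K(\beta),g/\beta)}{\CN\beta}+O(V(B)^{1/2}).
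\end{equation}

\smallskip
\textbf{Step 1} (Invariance in $g$). We show that $\psi(x,gg_0)=\psi(x,g)$ for $g_0\in K_\R^+$. Let $U$ be a small neighborhood of $1$. The function $a_K$ takes at most $2k$ values on primes. By (H2), there is $c>0$ such that for all large $t\in\N$ and all $0\le i\le2k$, some value $x(t,i)$ is taken by at least $n_t=\lfloor c2^{dt}/t\rfloor$ primes $\pi\equiv1\pmod q$ in $2^tg_0^iU$.

By the pigeonhole principle, there are $i<i'$, a vector $x_0$, and a set $\mathcal T$ with $\sum_{t\in\mathcal T}1/t=\infty$, such that $x(t,i)=x(t,i')=x_0$ for all $t\in\mathcal T$. For each $t\in\mathcal T\cap[T]$, put $n_t$ of these primes from $2^tg_0^iU$ in a set $B$, and $n_t$ from $2^tg_0^{i'}U$ in a set $B'$. If $U$ is small, the elements of each set are non-associate, because the units are discrete. Moreover, $\sigma(B),\sigma(B')\to\infty$ as $T\to\infty$.

Pair the elements $\pi\in B$ and $\pi'\in B'$ that have the same $t$, so that $\pi'/\pi\in g_0^{i'-i}UU^{-1}$. Apply \eqref{E:harm} to $B$ at $g$, and to $B'$ at $gg_0^{i'-i}$. Paired terms have nearly equal normalized weights, and by \eqref{E:cont} nearly equal values. Letting $T\to\infty$, we get
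\[
\sup_{x,g}|\psi(x,g)-\psi(x,gg_0^{i'-i})|\le\varepsilon_U,
\]
where $\varepsilon_U\to0$ as $U$ shrinks. Since $i'-i$ divides $(2k)!$, the function $\psi$ is invariant under $g_0^{(2k)!}$. The group $K_\R^+$ is divisible, so the claim follows.

\smallskip
\textbf{Step 2} (Invariance in $x$). We have $(h,1)\in\Theta_q$. Adding a large multiple of $|\mathrm{Cl}_q|$ times the sum of all frequent pairs, we can write $h=h'-h''$, where $(h',1)$ and $(h'',1)$ are sums of frequent pairs, with repetitions allowed.

Write $(h',1)=\sum_{i=1}^r(x_i,c_i)$. Choose pairwise disjoint finite sets $B_i$ of prime ideals of type $(x_i,c_i)$, with each $\sigma(B_i)$ large. Every ideal in $B=B_1\cdots B_r$ has a totally positive generator $\beta\equiv1\pmod q$, and $a_K(\beta)=h'$. Also, $V(B)$ is as small as we please. So \eqref{E:harm} and Step 1 give $\psi(x+h',g)=\psi(x,g)$. The same holds for $h''$, and hence for $h$.
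\end{proof}

\subsection{Values modulo $H_K$}
Call a prime ideal $\fp\nmid q_0$ \emph{exceptional} if $(a_K(\fp),[\fp])\in\Z^k\times\mathrm{Cl}_{q_0}$ is not frequent. The sum of $1/\CN\fp$ over these ideals converges. Let $z\ge q_0$. We call $\alpha\in K^*$
\begin{itemize}
\item \emph{$z$-regular} if $\ord_\fp\alpha=0$ for all exceptional $\fp$ above primes $p>z$;
\item \emph{$z$-trivial} if it is totally positive and $\ord_\fp(\alpha-1)>\ord_\fp q_0$ for all $\fp$ above primes $p\le z$.
\end{itemize}

\begin{lemma}\label{L:coset}
\begin{enumerate}
\item If $\alpha,\beta$ are $z$-regular and $\alpha/\beta$ is $z$-trivial, then $a_K(\alpha)-a_K(\beta)\in H_K$.
\item Let $\xi\colon\Z^2\to\CO$ be linear with image of finite index, let $\varepsilon>0$, and let $z$ be large in terms of $\xi$ and $\varepsilon$. Take any window for which the index of $\Lambda$ has no prime factor above $z$. Then $\xi(v)$ is $z$-regular for all but a proportion $\varepsilon+o(1)$ of the $v\in ND\cap\Lambda$.
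\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the ideal $(\alpha/\beta)$ has trivial class in $\mathrm{Cl}_{q_0}$ and is a product of powers of primes of frequent type. So $(a_K(\alpha/\beta),1)\in\Theta_{q_0}$.

In (2), for a fixed $\fp$ above a prime $p>z$, the condition $\fp\mid\xi(v)$ has relative density $1/\CN\fp$. Distinct elements of $\fp$ are $\gg(\CN\fp)^{1/d}$ apart. Hence the number of $v\in ND$ with $0\ne\xi(v)\in\fp$ is $O(N^2/\CN\fp)$, uniformly in $\fp$. By dominated convergence, the upper density in question is at most the sum of $1/\CN\fp$ over the exceptional $\fp$ above primes $p>z$.
\end{proof}

\subsection{Gowers uniformity}
Let $\CB_J$ be the partition of $[N]$ generated by the residue classes modulo $J$ and the intervals $((j-1)N/J,jN/J]$. We need the following uniform variant of \cite[Proposition 6.1]{Fr25}. Its proof follows the plan of \cite{FH17}.

\begin{proposition}\label{P:unif}
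For $t\in\N$ and $\varepsilon>0$ there is $J_0$ with the following property. For all large $N$ and every $\phi\colon\Z^k\to[-1,1]$, there is $J\le J_0$ such that $f=\phi\circ a$ satisfies
\[
\|f-\E(f|\CB_J)\|_{U^{t+1}[N]}\le\varepsilon.
\]
\end{proposition}

\begin{proof}
We may assume $0\le f\le1$. Apply (G2) with a small $\varepsilon_1$ and a growth function to be chosen. Write $f_{\rm nil}=b+\xi$, where $b(n)=\int F(x,n\bmod q,n/N)\,dx$.

We claim that for each $\eta>0$ there is $C=C(M,\eta)$ such that for distinct primes $p,p'>C$,
\begin{equation}\label{E:pp}
\big|\E_{n\le N/\max(p,p')}\,\xi(pn)\xi(p'n)\big|\le\eta,
\end{equation}
provided $\mathcal F(M)$ and $N$ are large in terms of $M,\eta,p,p'$.

Suppose not. Split the range into $O_{M,\eta}(1)$ progressions $qn+r$ of comparable lengths, on which the last two arguments of $F$ are nearly constant in both factors. On one of them, (G3) applies to the orbit $(g(p(qn+r)),g(p'(qn+r)))$ in $(G/\Gamma)^2$. It gives a non-zero horizontal character $(\chi_1,\chi_2)$ of size at most $C(M,\eta)$; this defines $C$.

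Let $i\ge1$ be maximal such that $\chi_1$ or $\chi_2$ is non-zero on $G_{(i)}$. The coefficient of $\binom ni$ is then $\chi(g_i)$, where
\[
\chi=q^i(p^i\chi_1+p'^i\chi_2).
\]
Thus $\|\chi(g_i)\|\ll_{M,\eta,p,p'}N^{-i}$. The character $\chi$ vanishes on $G_{(i+1)}$. It does not vanish on $G_{(i)}$, because $p^ix+p'^ix'=0$ has no non-zero integer solution with $|x|,|x'|\le C$. This contradicts irrationality, and \eqref{E:pp} follows.

Some set $\CP_i$ has divergent sum of reciprocals, and $f(pn)$ does not depend on $p\in\CP_i$. Choose $\eta$ small in terms of $M$ and $\varepsilon_1$, and then a finite set $B\subset\CP_i\cap(C,\infty)$ with $\sigma(B)$ large. For $\mathcal F(M)$ large, Lemma \ref{L:katai} gives $|\langle\xi,f\rangle|\le\varepsilon_1^2$.

The argument for \eqref{E:pp}, applied to the single orbit $g(qn+r)$, gives $|\langle\xi,b\rangle|\le\varepsilon_1^2$. By (G4), also $|\langle\xi,f_{\rm unf}\rangle|\le\varepsilon_1^2$. Since $\xi=f-b-f_{\rm sml}-f_{\rm unf}$, we obtain
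\[
\|\xi\|_2^2\le3\varepsilon_1^2+\varepsilon_1\|\xi\|_2,
\]
and so $\|\xi\|_2\le3\varepsilon_1$.

Let $J=q\lceil M/\varepsilon_1\rceil$. Then $|b-\E(b|\CB_J)|\le\varepsilon_1$. For $\mathcal F(M)$ large, (G4) gives $|\E(f_{\rm unf}|\CB_J)|\le\varepsilon_1$. Therefore $f-\E(f|\CB_J)-f_{\rm unf}$ is bounded by $2$ and has $L^2$ norm at most $6\varepsilon_1$. Its $U^{t+1}[N]$ norm is thus small with $\varepsilon_1$. All the requirements on $\mathcal F(M)$ depend only on $M$, $t$, $\varepsilon_1$, and the partition, so one growth function meets them.
\end{proof}

\section{Several forms - Proof of Theorem \ref{T:inv}}

Now $K$ is the splitting field of $Q$. There is an injective linear map $\xi_0\colon\Z^2\to\CO$ such that $|Q|$ is a rational multiple of $\CN\circ\xi_0$. For $i\in[s]$ put $\xi_i=L_i$, a map into the integers of $\Q$.

\subsection{Reductions}
For part (1) we use $\alpha=\xi_0(v)$ as the variable. Multiplying the forms by constants only translates $Y$. So we may regard the $L_i$ as linear maps $\CO\to\Z$, and take
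\[
Y(\alpha)=\big(a_K(\alpha),a(L_1(\alpha)),\dots,a(L_s(\alpha))\big).
\]
The set $\xi_0(\Lambda)$ is a finite union of classes modulo some $q\in\N$. Cutting the region along the lines $L_i=0$ and changing signs, we may assume that $0<L_i\le C$ on it, for some $C\in\N$. Put
\[
S_N(\Phi)=N^{-2}\sum_{\alpha\in ND,\ \alpha\equiv\alpha_0\,(q)}\Phi(Y(\alpha)),\qquad\Delta_h\Phi=\Phi(\cdot+h)-\Phi.
\]
We must show that $S_N(\Delta_h\Phi)=o(1)$. It suffices to treat $h=(h_0,\dots,h_s)\in\bH$ with only one non-zero entry.

Call a finite set $B$ of balanced primes of $\CO$ \emph{suitable} if
\begin{itemize}
\item its elements lie above distinct split rational primes;
\item $a_K$ is constant on $B$;
\item for distinct $\pi,\pi'\in B$, the $2s$ forms $L_i(\pi\alpha),L_i(\pi'\alpha)$ are pairwise independent.
\end{itemize}
There are suitable sets with $\sigma(B)$ arbitrarily large. For the first two conditions use (H1). For the third, write $L_i(\alpha)=\operatorname{Tr}(\lambda_i\alpha)$, and use only primes $\pi$ such that all the $\lambda_i$ are units at $\pi$ and $\bar\pi$. Then $\lambda_i\pi/(\lambda_{i'}\pi')$ has different valuations at $\pi$ and $\bar\pi$, so it is not rational.

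\subsection{Product functions}
\begin{lemma}\label{L:prod}
We have $S_N(\Delta_h\Phi)=o(1)$, uniformly over $\Phi(x_0,\dots,x_s)=\prod_i\phi_i(x_i)$ with $|\phi_i|\le1$.
\end{lemma}

\begin{proof}
The quantity $S_N(\Delta_h\Phi)$ has the form
\begin{equation}\label{E:prod}
N^{-2}\sum_{\alpha\in ND,\ \alpha\equiv\alpha_0\,(q)}f_0(\alpha)\prod_{i=1}^sf_i(L_i(\alpha)).
\end{equation}
Here $f_0$ is a function of $a_K(\alpha)$, the other $f_i$ are functions of $a(n)$, and one factor is a difference $\Delta_{h_i}\phi_i$.

First keep $f_0$, and let $f_1,\dots,f_s$ be arbitrary functions bounded by $2$. For every $\varepsilon>0$ there is $\delta>0$ such that \eqref{E:prod} is at most $\varepsilon$ in absolute value for large $N$, whenever some $f_i$, $i\ge1$, has $U^{2s+1}[CN]$ norm at most $\delta$. To see this, apply Lemma \ref{L:katai} with $f=f_0$ and a suitable $B$ with $\sigma(B)$ large. Each of the finitely many correlations involves $2s$ pairwise independent forms, a convex set, and congruences modulo $q$. So (G1) makes it as small as required.

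By Proposition \ref{P:unif}, we may therefore replace each $f_i$, $i\ge1$, by $\E(f_i|\CB_{J_i})$ on $[CN]$. The total error is at most $s\varepsilon$, and the $J_i$ are bounded in terms of $\varepsilon$.

If the difference occurs at an index $i\ge1$, then $\E(f_i|\CB_{J_i})=o(1)$ by Proposition \ref{P:one} for $\Q$. If it occurs at $i=0$, the new sum is a combination of boundedly many sums of $f_0$, each over a residue class in a dilate of a convex set from a fixed finite list. These sums are $o(N^2)$ by Proposition \ref{P:one} for $K$.
\end{proof}

\subsection{Control by the cut norm}
For a product probability measure $\lambda$ on $(\Z^k)^{s+1}$, define
\[
\|\Phi\|_\lambda=\sup_{|\phi_i|\le1}\Big|\int\Phi(x)\prod_{i=0}^s\phi_i(x_i)\,d\lambda(x)\Big|,
\]
where the $\phi_i$ are real valued. The next proposition is the main step of the proof.

\begin{proposition}\label{P:cut}
For every $\varepsilon>0$ there are $\delta>0$, a finite set $\CC\subset(\Z^k)^{s+1}$, and product probability measures $\lambda_N$ such that the following holds for large $N$. If $\Phi$ takes values in $[-1,1]$ and $\|\Phi(\cdot+c)\|_{\lambda_N}\le\delta$ for all $c\in\CC$, then $|S_N(\Phi)|\le\varepsilon$.
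\end{proposition}

\begin{proof}
Let $u$ be a large integer, $y=N^{1/u}$, and $\delta=e^{-u}$. Fix a suitable $B$ with $\sigma(B)\ge e^u$. Implied constants in this proof do not depend on $u$, on $B$, or on the parameters $z,W$ chosen below. The terms $o(1)$ may depend on all of them.

\smallskip
\textbf{Step 1} (Removing the large primes of the quadratic form). Write $Y=Y^-+Y^+$, where $Y^-$ counts the primes $\le y$ and $Y^+$ counts the others. For large $N$, all entries of $Y^+$ lie in $[0,3u]$. So $Y^+$ takes $O(u^{k(s+1)})$ values.

Fix one such value $c^+$. Its contribution to $S_N(\Phi)$ is $N^{-2}\sum_\alpha f(\alpha)\xi(\alpha)$, where
\[
f(\alpha)=\one_{Y_0^+(\alpha)=c_0^+},\qquad
\xi(\alpha)=\one_{\alpha\in ND,\ \alpha\equiv\alpha_0\,(q)}\ \Phi(Y^-(\alpha)+c^+)\prod_{i=1}^s\one_{Y_i^+(\alpha)=c_i^+}.
\]
For large $N$ we have $f(\pi\alpha)=f(\alpha)$ for all $\pi\in B$. We will show that, for some $\kappa'>0$ depending only on $s$ and all distinct $\pi,\pi'\in B$,
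\begin{equation}\label{E:corr}
\Big|\sum_\alpha\xi(\pi\alpha)\xi(\pi'\alpha)\Big|\ll\big(e^{-\kappa'u}+o(1)\big)N^2/\CN\pi.
\end{equation}
Lemma \ref{L:katai} then gives
\[
|S_N(\Phi)|\ll u^{k(s+1)}\big(e^{-u/2}+e^{-\kappa'u/2}\big)+o(1),
\]
which proves the proposition once $u$ is large.

\smallskip
\textbf{Step 2} (Freezing the smallest primes). For a pair $\pi\ne\pi'$, let $G_0$ be the norm form, and for $i\in[s]$ put
\[
G_i(\alpha)=L_i(\pi\alpha),\qquad G_{s+i}(\alpha)=L_i(\pi'\alpha).
\]
For $j\in[2s]$ choose a non-zero $w_j\in\CO$ with $G_j(w_j)=0$. Then $G_i(w_j)\ne0$ whenever $i\ne j$, including $i=0$.

Choose $z\ge e^u$ larger than $q$, the absolute discriminant of $K$, the norms of the elements of $B$, and all the numbers $|G_i(w_j)|$ for all pairs. Let $W=q\prod_{p\le z}p^t$. Take $t$ so large that, for every pair, all but a proportion $e^{-u}$ of the classes modulo $W$ satisfy $p^t\nmid G_i(\alpha)$ for all $p\le z$ and all $i$. Call these classes good.

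The sum in \eqref{E:corr} is supported on $ND'$, where $D'=\pi^{-1}D\cap\pi'^{-1}D$ is convex and has volume at most $\vol(D)/\CN\pi$. We may assume that this volume is positive. The classes that are not good make an acceptable contribution. So it suffices to bound the average over $ND'\cap E$, for each good class $E$ on which $\pi\alpha\equiv\pi'\alpha\equiv\alpha_0\pmod q$.

On $E$, the exponents of the primes $p\le z$ in each $G_i(\alpha)$ are constant. Put
\[
Z_i(\alpha)=\sum_{z<p\le y}\ord_p(G_i(\alpha))\,a(p).
\]
Then on $ND'\cap E$ the summand equals $\Psi(\alpha)\prod_{j=1}^{2s}\theta_j(G_j(\alpha))$, where the $\theta_j$ are indicator functions and
\[
\Psi=\Phi\big(c+(Z_0,Z_1,\dots,Z_s)\big)\cdot\Phi\big(c'+(Z_0,Z_{s+1},\dots,Z_{2s})\big).
\]
The vectors $c,c'$ depend only on $c^+,\pi,\pi'$, and $E$. Let $\CC$ be the finite set of all vectors that can arise in this way. It does not depend on $N$ or $\Phi$.

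\smallskip
\textbf{Step 3} (Removing the remaining large primes). Replace $\alpha$ by $\alpha+W\sum_jn_jw_j$ and average over $1\le n_j\le\sqrt N$. This changes the average over $ND'\cap E$ by $o(1)$. The factor $\theta_j\circ G_j$ does not depend on $n_j$. Applying Cauchy--Schwarz once in each $n_j$, and then Jensen's inequality in $\alpha$, we get
\begin{equation}\label{E:box}
\Big|\E_{\alpha\in ND'\cap E}\,\Psi(\alpha)\prod_j\theta_j(G_j(\alpha))\Big|^{4^s}\le\E\prod_{\omega\in\{0,1\}^{2s}}\Psi(\alpha_\omega)+o(1).
\end{equation}
Here $\alpha_\omega=\alpha+W\sum_jn_j^{(\omega_j)}w_j$, and the last average is over $\alpha\in ND'\cap E$ and all $1\le n_j^{(0)},n_j^{(1)}\le\sqrt N$.

\smallskip
\textbf{Step 4} (Passing to independent variables). Consider the polynomials $G_i(\alpha_\omega)$ in these $4s+2$ integer variables. For $i\ge1$, the polynomial $G_i(\alpha_\omega)$ does not depend on $\omega_i$, and we list it only once.

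Given two distinct polynomials $G_i(\alpha_\omega)$ and $G_{i'}(\alpha_{\omega'})$ on the list, some variable occurs in the first and not in the second, after possibly exchanging them. If $i=i'$, take $n_j^{(\omega_j)}$ for some $j\ne i$ with $\omega_j\ne\omega_j'$. If $i\ne i'$ and $i'\ge1$, take $n_j^{(\omega_j)}$ with $j=i'$. The leading coefficient in this variable is $G_i(Ww_j)$, which is coprime to every $p>z$. So the two polynomials vanish simultaneously modulo $p$ with probability $O(p^{-2})$.

Each $\alpha_\omega$ is uniform modulo $p^2$ when the variables are. Hence hypothesis (1) of Lemma \ref{L:sieve} holds. We have $\rho(p)=1$ for the linear forms, and for $G_0$ we have $\rho(p)=2$ or $0$ according as $p$ is split or inert. Hypothesis (2) holds by counting lattice points.

Thus, at a cost $O(e^{-\kappa u}+1/z)+o(1)$, we may replace the $Z_i(\alpha_\omega)$ in \eqref{E:box} by independent random variables $Z_{i,\omega}$, where $Z_{i,\omega}$ ignores $\omega_i$ for $i\ge1$. Their laws depend only on $z$, $y$, and whether $i=0$. Let $\lambda_N$ be the law of $(Z_{0,\mathbf0},\dots,Z_{s,\mathbf0})$.

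Single out the factor $\Phi(c+(Z_{0,\mathbf0},\dots,Z_{s,\mathbf0}))$. Every other factor involves at most one of these $s+1$ variables. Indeed, the second factor with $\omega=\mathbf0$ involves only $Z_{0,\mathbf0}$. A factor with $\omega\ne\mathbf0$ does not involve $Z_{0,\mathbf0}$, and it involves $Z_{i,\mathbf0}$ only if $\omega$ is the $i$-th basis vector.

Conditioning on all the other variables, we see that the expectation is at most $\|\Phi(\cdot+c)\|_{\lambda_N}\le\delta$. So the right side of \eqref{E:box} is $O(e^{-\kappa u})+o(1)$. This proves \eqref{E:corr} with $\kappa'=\kappa/4^s$.
\end{proof}

\subsection{Proof of part (1)}
Given $\varepsilon>0$, take $\delta,\CC,\lambda_N$ from Proposition \ref{P:cut}. Define a product measure $\lambda_N'$ as follows. Its $i$-th factor is the average of the translates of the $i$-th factor of $\lambda_N$ by the $i$-th entries of the elements of $\CC\cup(\CC+h)$.

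For $c\in\CC\cup(\CC+h)$, the translate of $\lambda_N$ by $c$ has a density with respect to $\lambda_N'$ that is a product of functions of one coordinate, each bounded by $2|\CC|$. Hence, for every bounded $\Psi$,
\[
\|\Psi(\cdot+c)\|_{\lambda_N}\le(2|\CC|)^{s+1}\|\Psi\|_{\lambda_N'}.
\]

By the weak regularity lemma \cite{FrK99}, we can partition each factor $\Z^k$ into a number of sets bounded in terms of $\delta,|\CC|,s$, so that the conditional expectation $\Phi_1$ of $\Phi$ on the product partition satisfies
\[
\|\Phi-\Phi_1\|_{\lambda_N'}\le\delta(2|\CC|)^{-s-1}.
\]
We put $\Phi_1=0$ on null cells. Proposition \ref{P:cut} applies to $(\Phi-\Phi_1)/2$ and to its translate by $h$. Lemma \ref{L:prod} applies to each of the boundedly many cells of $\Phi_1$. Therefore $|S_N(\Delta_h\Phi)|\le4\varepsilon+o(1)$, uniformly in $\Phi$. \qed

\subsection{Proof of part (2)}
We return to the variable $v$. Given $\varepsilon>0$, choose $z$ larger than the index of $\Lambda$, so that Lemma \ref{L:coset}(2) applies to $\xi_0,\dots,\xi_s$. Let $W$ be a high power of $\prod_{p\le z}p$. Then $\Lambda$ is a union of classes modulo $W$, and all but a proportion $\varepsilon$ of them satisfy
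\[
\ord_\fp\xi_i(v)+\ord_\fp q_0<\ord_\fp W
\]
for all $i$ and all $\fp$ above primes $p\le z$.

Suppose that $v,v'$ lie in the same such class and in the same component of $\{QL_1\cdots L_s\ne0\}$. Then each $\xi_i(v)/\xi_i(v')$ is $z$-trivial. By Lemma \ref{L:coset}, outside a proportion $O(\varepsilon)+o(1)$ of the points, $Y(v)+\bH$ is determined by the class and the component of $v$. Its law is thus within $O(\varepsilon)+o(1)$ of a fixed probability measure. So the laws form a Cauchy sequence in total variation. \qed

\section{Convergence and recurrence - Proof of Theorems \ref{T:conv} and \ref{T:rec}}

Choose the partition of the primes so that every $T_{j,p}$ is constant on each part. Then $T_{j,r}=S_j^{a(r)}$ for some $\Z^k$-actions $S_j$. Put
\[
\br(v)=\big(a(R_1(v)),\dots,a(R_\ell(v))\big)=(a(c_j))_j+\tau(Y(v)),
\]
where $\tau(x_0,\dots,x_s)=(\sum_ib_{ij}x_i)_{j\in[\ell]}$. Let $\Sigma=\tau(\bH)$.

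\subsection{A formula for the limit}
Let $\Sigma'$ be a finite index subgroup of $\Sigma$. By Theorem \ref{T:inv}, for each coset $c$ of $\Sigma'$ the proportion of $v\in ND\cap\Lambda$ with $\br(v)\in c$ has a limit $\nu(c)$. These limits sum to $1$, and they are equal for cosets contained in the same coset of $\Sigma$.

Let $\Psi$ be a bounded function from $(\Z^k)^\ell$ to a Hilbert space. We say that $\Psi$ has \emph{mean} $M(c)$ on $c$ if the averages of $\Psi(\bx+\cdot)$ over growing boxes in $\Sigma'$ converge to $M(c)$, uniformly in $\bx\in c$. If $\Psi$ has a mean on every coset, then
\begin{equation}\label{E:limit}
\lim_{N\to\infty}\E_{v\in ND\cap\Lambda}\,\Psi(\br(v))=\sum_c\nu(c)M(c).
\end{equation}
Indeed, Theorem \ref{T:inv}(1) lets us replace $\Psi$ by its average over any fixed box in $\Sigma'$. Theorem \ref{T:inv}(2) lets us restrict attention to finitely many cosets.

If the linear parts are independent, the rank condition gives $\Sigma\supset(bH)^\ell$ for some $b\in\N$. This subgroup has finite index in $\Sigma$, because $\Sigma\subset Z_\Q^\ell$ and $H$ has finite index in $Z_\Q$.

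\subsection{Proof of Theorem \ref{T:conv}}
Apply \eqref{E:limit} to $\Psi(\bx)=\prod_jS_j^{x_j}F_j$. In the nilpotent case take $\Sigma'=\Sigma$; the means exist by (E1).

In the independent case take $\Sigma'=(bH)^\ell$. The averages over product boxes factor. By the mean ergodic theorem, the mean on $\bx+\Sigma'$ is
\begin{equation}\label{E:mean}
\prod_{j=1}^\ell S_j^{x_j}\,\E(F_j|\CI_j),
\end{equation}
where $\CI_j$ is the $\sigma$-algebra of sets invariant under $S_j^h$ for all $h\in bH$. \qed

\subsection{Proof of Theorem \ref{T:rec}}
We use the window $((0,1]^2,\Z^2)$. The first task is to find cosets of positive mass.

\begin{lemma}\label{L:pos}
There is $x_0\in\Z^k$ such that $\bx_0=(o_1x_0,\dots,o_\ell x_0)$ satisfies $\nu(n\bx_0+\Sigma)>0$ for every $n\in\N$.
\end{lemma}

\begin{proof}
For $0\le i\le s$ write
\[
\xi_i(v_0+tw)=\gamma_it^{\epsilon_i}(1+\beta_it),\qquad\gamma_i\ne0,\quad\epsilon_i\in\{0,1\},
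\]
with $\gamma_i,\beta_i$ in $K$ if $i=0$, and in $\Q$ otherwise. Choose $z$ so large that the $\gamma_i$ are $z$-regular, the denominators of $w$ are at most $z$, and Lemma \ref{L:coset}(2) holds for each $\xi_i$ with $\varepsilon=1/(2s+2)$. Let $t_0$ be a high power of $\prod_{p\le z}p$, and let $t=t_0^n$. Then $v_0+tw\in\Z^2$, and $\ord_\fp(\beta_it)>\ord_\fp q_0$ for all $\fp$ above primes $p\le z$.

Take $v\in\CU$ congruent to $v_0+tw$ modulo a sufficiently high power of $t$. The real embeddings of $\xi_i$ have constant signs on $\CU$, and these are the signs of the embeddings of $\gamma_i$. Hence $\xi_i(v)/(\gamma_it^{\epsilon_i})$ is $z$-trivial.

The open cone $\CU$ meets $(0,\infty)^2$. So, by Lemma \ref{L:coset}(2), those $v\in\N^2$ as above for which all the $\xi_i(v)$ are $z$-regular have positive lower density. For them, Lemma \ref{L:coset}(1) shows that $\br(v)+\Sigma$ is unchanged when each $\xi_i(v)$ is replaced by $\gamma_it^{\epsilon_i}$ in \eqref{E:R}. This replacement turns $|R_j(v)|$ into the leading term of $|R_j(v_0+tw)|$, which is $t^{o_j}$. Thus $\br(v)\in n\bx_0+\Sigma$, with $x_0=a(t_0)$.
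\end{proof}

Let $\Psi(\bx)=\mu(A\cap S_1^{-x_1}A\cap\dots\cap S_\ell^{-x_\ell}A)$, so that $I(v)=\Psi(\br(v))$.

For part (1), the function $(n,\bx)\mapsto\Psi(n\bx_0+\bx)$ has a positive mean over the group $\Z\times\Sigma$, by (E1) and (E2). This mean is the Ces\`aro limit of $M(n\bx_0+\Sigma)$ over $n\in\N$. So one of these coset means is positive. All terms in \eqref{E:limit} are non-negative, and Lemma \ref{L:pos} shows that one of them is positive.

For part (2), take $\Sigma'=(bH)^\ell$. By \eqref{E:mean},
\[
M(n\bx_0+\Sigma')=\int\one_A\prod_{j=1}^\ell S_j^{no_jx_0}\,\E(\one_A|\CI_j)\,d\mu.
\]
At most one factor depends on $n$. Averaging over $n$ replaces it by the conditional expectation of $\one_A$ on a smaller $\sigma$-algebra. By (E3) and Lemma \ref{L:pos}, there is a coset $c$ with $\nu(c)>0$ and $M(c)\ge\mu(A)^{\ell+1}-\varepsilon/2$. Now \eqref{E:limit} gives
\[
\lim_{N\to\infty}\E_{v\in[N]^2}\,\one_c(\br(v))\big(I(v)-\mu(A)^{\ell+1}+\varepsilon\big)\ge\nu(c)\varepsilon/2>0,
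\]
and the claim follows. \qed

\subsection{Proof of Corollary \ref{C:van}}
The group $\Sigma$ contains $H\times\{0\}^{\ell-1}$. By Theorem \ref{T:inv}(1) and the mean ergodic theorem, we may replace $F_1$ by its projection $F_1'$ on the functions invariant under $S_1^h$, $h\in H$.

The spectral measure of $F_1'$ is absolutely continuous with respect to that of $F_1$. It is carried by the functions $\chi\circ a$, where $\chi$ is a character of $\Z^k$ that is trivial on $H$. By Lemma \ref{L:coset}, such a function equals $1$ on at least two thirds of some progression $1+W\N$, so its mean there does not tend to zero. Since $F_1$ is aperiodic, $F_1'=0$. \qed

\section{A counterexample - Proof of Theorem \ref{T:counter}}

The functions $R$, $m/n$, and $(m+n)/n$ are multiplicatively independent modulo constants, and hence so are $R_1,R_2,R_3$. We realize a polynomial phase by an action, as in the quadratic example of \cite[Section 9.1]{Fr25}. Prescribing a polynomial on a sparse set of differences is a device familiar from Szemer\'edi's theorem with random differences \cite{Al20}.

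\subsection{The action}
Let $V=\bigoplus_p\F_5$, and for $r\in\Q_+^*$ let $\langle r\rangle=(\ord_pr\bmod5)_p\in V$. Then $\langle R_j\rangle=j\langle R\rangle$ for $j=1,2,3$. For a family $\mathcal T$ of three-element sets of primes, define
\[
P(x)=\sum_{\{p,p',p''\}\in\mathcal T}x_px_{p'}x_{p''},\qquad x\in V.
\]
The functions $V\to\F_5$ whose third differences all vanish form a compact metrizable group $X_0$. Let $X=P+X_0$, with the translate of Haar measure. The maps
\[
(T_rf)(x)=f(x+\langle r\rangle)
\]
are affine bijections of $X$, and they define a multiplicative action.

Let $F(f)=e(f(0)/5)$. Every $f\in X$ satisfies
\[
f(3x)-3f(2x)+3f(x)-f(0)=6P(x)=P(x).
\]
With $F_1=F^3$, $F_2=F^{-3}$, and $F_3=F$, we obtain
\[
T_{R_1}F_1\cdot T_{R_2}F_2\cdot T_{R_3}F_3=e(P\langle R\rangle/5)\,F.
\]
It remains to choose $\mathcal T$ so that $\E_{m,n\in[N]}\,e(P\langle R(m,n)\rangle/5)$ does not converge.

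\subsection{The cubic form}
The integers in $[N]$ with a prime factor above $N^{3/4}$ have density $\log(4/3)+o(1)$. Call $(m,n)\in[N]^2$ \emph{special} if $m,m+n,m+2n$ all belong to this set and their large prime factors are distinct. Only $o(N^2)$ pairs $(m,n)$ have a common prime factor above $N^{3/4}$. So Varnavides' form of Roth's theorem \cite{Va59} gives at least $cN^2$ special pairs for large $N$, where $c>0$ is absolute.

Let $\mathcal T_N$ consist of the triples of large primes of the special pairs, and let $P_N$ be the associated cubic form. It has two properties.

First, for a special pair, exactly three primes above $N^{3/4}$ occur in $R(m,n)$, with exponents $1,-2,1$. Hence $P_N\langle R(m,n)\rangle=-2$.

Second, if $P_N\langle R(m,n)\rangle\ne0$, then all three primes of some triple in $\mathcal T_N$ divide $m(m+n)(m+2n)$. Since $|\mathcal T_N|\le N^2$, the pairs $(m,n)\in\N^2$ for which this happens have upper density at most
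\[
\sum_{\{p,p',p''\}\in\mathcal T_N}\frac{27}{pp'p''}\le27N^{-1/4}.
\]

Choose $N_1<M_1<N_2<M_2<\cdots$ so that
\begin{itemize}
\item $\sum_l28N_l^{-1/4}\le c/4$ and $N_{l+1}^{3/4}>3M_l$;
\item for every $N\ge M_l$, the proportion of pairs in $[N]^2$ with $P_{N_l}\langle R\rangle\ne0$ is at most $28N_l^{-1/4}$.
\end{itemize}
Let $\mathcal T=\bigcup_l\mathcal T_{N_l}$, so that $P=\sum_lP_{N_l}$. On $[M_l]^2$, all terms with index greater than $l$ vanish at $\langle R\rangle$.

For $N=M_l$, we have $P\langle R\rangle=0$ outside a proportion $c/4$ of the pairs. The real part of the average is therefore at least $1-c/2$.

For $N=N_l$, we have $P\langle R\rangle=-2$ on a proportion at least $3c/4$ of the pairs. Since $\cos(4\pi/5)<0$, the real part is at most $1-3c/4$. So the averages do not converge. \qed

\section{Further directions}

\subsection{Recurrence for arbitrary actions}
The second half of Conjecture 2 remains open. Theorem \ref{T:counter} shows that the averages in it need not converge, even for independent families. We can prove it when only two linear forms occur. In that case all the $R_j$ are integer powers of one function $R$ as below.

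\begin{proposition}\label{P:two}
Let $R=cL_1/L_2$, where $c\in\Q_+^*$ and $L_1,L_2$ are independent forms with non-negative coefficients. Suppose that $R=1$ at some point of $\Z_+^2$. For an arbitrary action, $\ell\in\N$, and $\mu(A)>0$, put $J(r)=\mu(\bigcap_{|j|\le\ell}T_r^{-j}A)$. Then
\[
\liminf_{N\to\infty}\E_{v\in[N]^2}J(R(v))>0.
\]
\end{proposition}

\begin{proof}
Suppose that the averages tend to $0$ along $N_l$. The values of $R$ on $(0,\infty)^2$ include an open interval $U$ with endpoint $1$. We construct $r_1,r_2,\ldots\in U\cap\Q$ such that $\prod_{i\in\alpha}r_i$ lies in $U$ and $J(\prod_{i\in\alpha}r_i)<1/\max\alpha$ for all non-empty finite sets $\alpha$. This contradicts (E2).

Given $r_1,\dots,r_{i-1}$, let $\mathcal G$ be the set of their subproducts, including $1$. Choose an open sector $\mathcal S\subset(0,\infty)^2$ on which $gR\in U$ for all $g\in\mathcal G$. For each $g\in\mathcal G$ there are $b\in\N$ and an injective integer matrix $M_g$ with
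\[
L_1(M_gv)=bgL_1(v),\qquad L_2(M_gv)=bL_2(v).
\]
Then $R(M_gv)=gR(v)$. For a constant $C$, the map $M_g$ sends the integer points of $\mathcal S\cap(0,N/C]^2$ into $[N]^2$. So the average of $\sum_{g\in\mathcal G}J(gR(v))$ over these points tends to $0$ along $N_l$. We can therefore take $r_i=R(v)$ for a suitable $v\in\mathcal S$.
\end{proof}

\subsection{Convergence for arbitrary actions}
The functions in Theorem \ref{T:counter} become dependent modulo fifth powers. This suggests a corrected form of the second half of Conjecture 1.

\begin{problem}
Let $R_1,\dots,R_\ell$ have degree $0$ and factor linearly, and suppose that their matrix of exponents has rank $\ell$ modulo every prime. Do the averages \eqref{E:avg} converge for every multiplicative action?
\end{problem}

\end{document}
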